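# Asymptotic stability of domain walls interacting with small localized pulses in the two-dimensional O(3) nonlinear sigma model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The interaction of a 180-degree domain wall with an arbitrary small, smooth, compactly supported pulse in the (2+1)-dimensional O(3) nonlinear sigma model is determined for all times. No symmetry is imposed. It is proved that the wall survives, that the pulse scatters into linear waves, and that two travelling waves run along the wall. They leave behind a permanent shift and isospin rotation, which are computed to leading order. The line kink of the two-dimensional sine-Gordon equation is a special case.

## I. Introduction

This paper gives a proof of the asymptotic stability of the planar domain wall (DW) of the (2+1)-dimensional anisotropic O(3) nonlinear sigma model (NSM).

The model has the Lagrangian

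$$\mathcal L=\tfrac12[\partial_\mu s\cdot\partial^\mu s+s_3^2-1],\qquad s\in S^2,\quad \mu=0,1,2,\tag{1}$$

and the field equation

$$\Box s+\lambda s-s_3e_3=0,\qquad \lambda=\partial_\mu s\cdot\partial^\mu s+s_3^2,\qquad \Box=\partial_t^2-\partial_x^2-\partial_y^2 .\tag{2}$$

For $s=(\sin\theta,0,\cos\theta)$ it becomes the sine-Gordon (SG) equation $2\Box\theta=-\sin2\theta$.

*Breather solutions*

In [1], collisions of DW with localized oscillating trial solutions (breathers) were simulated up to $t=270$. The wall survived in every run. When the wall had no isospin rotation, the breather broke up into linear waves, part of which ran along the wall. Related simulations for the $\phi^4$ model are in [2].

*Domain walls*

The static walls are $K(x+a,\varphi)$ with constant $a,\varphi$. The vector $K$ belongs to the orthonormal frame

$$\begin{aligned}K(z,\varphi)&=(\operatorname{sech}z\cos\varphi,\ \operatorname{sech}z\sin\varphi,\ \tanh z),\\ E_1&=(-\tanh z\cos\varphi,\ -\tanh z\sin\varphi,\ \operatorname{sech}z),\qquad E_2=(-\sin\varphi,\cos\varphi,0).\end{aligned}\tag{3}$$

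Put $K_0=K(x,0)$ and $\zeta=a+i\varphi$. If $\zeta$ is any function of $t+y$, or of $t-y$, then $K(x+a,\varphi)$ still solves (2) (cf. [3]). These waves do not decay, which is the main obstacle in two space dimensions.

On the line, asymptotic stability is known for the SG kink [4, 5] and for walls of the Schrödinger map equation [6]. For the planar $\phi^4$ kink it was proved in three space dimensions in [7], where waves on the wall disperse.

The closest result in two space dimensions is that of Chen and Yang [8]. They prove scattering in the energy space for perturbations of the $\phi^4$ kink that are *odd across the wall*. Oddness keeps the wall in place, and they defer its motion and "displacement memory" to future work.

Here the symmetry restriction is removed for model (1), which has two massless wall modes and derivative nonlinearities. I know of no earlier theorem of this kind for (1) or for the two-dimensional SG equation. The theorem does not contain that of [8], which treats an internal mode and rougher data.

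*Interactions*

Fix $R\ge1$ and $t_0=R+1$. Take smooth data at $t=t_0$, with $|s|=1$ and $s\cdot s_t=0$, such that

$$(s,s_t)=(K_0,0)\ \text{ for }x^2+y^2\ge R^2,\qquad \|s-K_0\|_{H^{410}}+\|s_t\|_{H^{409}}\le\varepsilon .\tag{4}$$

The shape, velocity and isospin rotation of the pulse are arbitrary. Its momentum and charge are

$$\mathcal P=-\iint s_t\cdot s_x\,dx\,dy,\qquad \mathcal J=\iint(s_1\partial_ts_2-s_2\partial_ts_1)\,dx\,dy .$$

**Theorem.** *There are $\varepsilon_0,C>0$, depending only on $R$, such that for $\varepsilon\le\varepsilon_0$ the solution of (2), (4) is smooth for all $t\ge t_0$ and has the form*

$$s=\sqrt{1-|u|^2}\,K+u_1E_1+u_2E_2,\qquad u=u_1+iu_2 ,\tag{5}$$

*with the frame evaluated at $(x+a(t,y),\varphi(t,y))$. The functions $u$ and $\zeta=a+i\varphi$ vanish for $|y|\ge t-1$, and the following statements hold.*

1. *The wall survives: $|\zeta|\le C\varepsilon$, and $|u|\le C\varepsilon(t^2-y^2)^{-1/2}\le C\varepsilon t^{-1/2}$ for $|y|<t-1$.*
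2. *Two waves run along the wall. There are $\Phi_\pm\in C^1(\mathbb R)$, vanishing on $(-\infty,1]$, with $|\Phi_\pm'(\xi)|\le C\varepsilon\xi^{-9/8}$ for $\xi\ge1$ and a common limit $\zeta_\infty=a_\infty+i\varphi_\infty$, such that*
$$\zeta=\Phi_+(t+y)+\Phi_-(t-y)-\zeta_\infty+O(\varepsilon t^{-1/8})\quad\text{uniformly in }y.$$
3. *The rest of the pulse scatters. There is a solution $u_+$ of $(\Box+1-2\operatorname{sech}^2(x+a_\infty))u_+=0$ such that*
$$\|u-u_+\|_{H^1(\mathbb R^2)}+\|\partial_t(u-u_+)\|_{L^2(\mathbb R^2)}\to0\qquad(t\to\infty).$$
*The energy norm of $u$ in each strip $|x|\le L$ tends to zero.*
4. *The final position and phase of the wall are $-a_\infty=\mathcal P/4+O(\varepsilon^2)$ and $\varphi_\infty=\mathcal J/4+O(\varepsilon^2)$.*

By Lorentz invariance, the theorem also describes a uniformly moving wall in its rest frame.

The proof uses several known tools:

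- the factorization of the linearized operator, as in [4];
- hyperbolic coordinates [9], in the variables along the wall only (cf. [7]);
- normal-form corrections [10];
- a parity cancellation in the equation of the wall, whose one-dimensional analogues appear in [5, 6].

The new difficulty is that the phase $\varphi$ rotates the radiation on the two sides of the wall in opposite directions, at any distance from it. This coupling is handled in subparts 3.3, 3.4 and 4.4.

The second part of the paper derives the equations and states the a priori estimate. The third and fourth parts prove that estimate. The fifth part determines the outcome of the interaction.

## II. Equations of the domain wall and of the radiation

Below, the constants in $\lesssim$ and $O(\cdot)$ depend only on $R$.

**2.1. Decomposition.** Write $S=\operatorname{sech}(x+a)$, $T=\tanh(x+a)$, $n=\sqrt{1-|u|^2}$ and $u=s\cdot E_1+is\cdot E_2$. For each $(t,y)$, fix $\zeta$ by

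$$\int Su\,dx=0.\tag{6}$$

At $s=K_0$, $\zeta=0$, the derivative of the left side in $\zeta$ is $-2\,\mathrm{Id}$. So (6) defines a unique small, smooth $\zeta$ as long as $\sup|s-K_0|$ is small. By finite speed of propagation, $s=K_0$ for $x^2+y^2\ge(t-1)^2$. Hence $\zeta=u=0$ for $|y|\ge t-1$.

Introduce

$$t=\tau\cosh r,\quad y=\tau\sinh r,\quad\sigma=\ln\tau,\quad\rho=e^{|r|},\quad\partial=(\partial_\tau,\tau^{-1}\partial_r).$$

Then

$$\Box':=\partial_t^2-\partial_y^2=\tau^{-2}(\partial_\sigma^2-\partial_r^2),\qquad Q(f,g):=f_tg_t-f_yg_y=f_\tau g_\tau-\tau^{-2}f_rg_r .$$

Since $t-|y|=\tau/\rho$, both $\zeta$ and $u$ vanish for $\tau\le\rho$. For $|x|\ge\tau$ we have $s=K_0$, that is,

$$u=S\tanh x-(T\cos\varphi+i\sin\varphi)\operatorname{sech}x.\tag{7}$$

**2.2. Equations of motion.** Let $\psi=x+\zeta$, $D_\mu=\partial_\mu-iT\varphi_\mu$ and $\langle f,g\rangle=\operatorname{Re}\bar fg$. Represent the vector $pK+q_1E_1+q_2E_2$ by the pair $(p,q)\in\mathbb R\times\mathbb C$. By (3), its derivative is represented by

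$$(\partial_\mu p-S\langle\psi_\mu,q\rangle,\ D_\mu q+pS\psi_\mu).$$

Apply this rule twice to $s=(n,u)$. Use $D_\mu S=-ST\psi_\mu$, $e_3=(T,S)$ and $s_3=nT+Su_1$. The complex component of (2) becomes

$$D^\mu D_\mu u+\lambda u+nS\big(\Box\zeta-TQ(\zeta,\zeta)\big)+2S\big(Q(\zeta,n)-n_x\big)-S^2\zeta^\mu\langle\zeta_\mu,u\rangle=0 .$$

Here $\lambda=1-2S^2-2(Su_1)_x$, up to terms at least quadratic in $(u,u_x,\partial u,\partial\zeta)$.

Put $\mathbf u=(u,u_x,u_{xx},\partial u,\partial u_x)$. The letter $c$ denotes any polynomial in $S,T$. The letter $\mathcal C$ denotes any finite sum of terms $c\,\Psi(u)\,\Pi$ of the following kind:

- $\Psi$ is smooth near $0$;
- $\Pi$ is a product of real components of $\mathbf u$, $\partial\zeta$ and $\Box\zeta$, with at least one factor from $\mathbf u$ and at most one from $\Box\zeta$;
- $\Pi$ has degree at least three, where $\Box\zeta$ counts as degree two.

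The equation then reads

$$(\Box+1-2S^2)u+S\Box\zeta=\mathcal N+2iTQ(\varphi,u)+STQ(\zeta,\zeta)+\mathcal C,\tag{8}$$

$$\mathcal N=2(Su_1)_x\,u-2S\langle u,u_x\rangle .$$

In (8), $\mathcal C$ contains no second derivatives of $u$.

Let $A=\partial_x+T$, $A^*=-\partial_x+T$ and $\Lambda=(1-\partial_x^2)^{1/2}$. Then

$$A^*A=-\partial_x^2+1-2S^2,\qquad AA^*=\Lambda^2,\qquad AS=0,\qquad A(Tg)=TAg+S^2g .$$

For $v=Au$ we have $\Box'v=A\Box'u+2S^2Q(a,u)+\mathcal C$. Applying $A$ to (8) therefore gives

$$(\Box+1)v=2iTQ(\varphi,v)+S^3Q(\zeta,\zeta)+A\mathcal N+2S^2Q(\zeta,u)+\mathcal C.\tag{9}$$

Applying $\Box'$ to (6) gives $\int S\Box'u\,dx=2\int STQ(a,u)\,dx+\int S\mathcal C\,dx$. Multiply (8) by $S$ and integrate in $x$. Since $\int S^2=2$ and $\int S^2T=0$,

$$\Box\zeta=\tfrac12\int S\mathcal N\,dx-\int STQ(\bar\zeta,u)\,dx+\int S\mathcal C\,dx.\tag{10}$$

**2.3. Rescaled equations.** Put $W=\tau^{1/2}v$ and $f=\Lambda^{-2}W=\frac12e^{-|x|}*W$. The kernel of $A$ is spanned by $S$, so (6) gives

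$$u=A^*\Lambda^{-2}v=\tau^{-1/2}(Tf-f_x).\tag{11}$$

Define

$$Z=(Z_+,Z_-),\quad Z_\pm=\zeta_\sigma\pm\zeta_r,\qquad\nu^2=1+\tfrac1{4\tau^2},\qquad P=\partial_\tau^2-\partial_x^2-\tau^{-2}\partial_r^2+\nu^2 .$$

Equation (9) becomes

$$PW=2iTQ(\varphi,W)+G_1+G_2+G_3,\tag{12}$$

$$G_1=\tau^{-3/2}S^3Z_+Z_-,\quad G_2=\tau^{1/2}\big(A\mathcal N+2S^2Q(\zeta,u)\big),\quad G_3=\tau^{1/2}\mathcal C-i\tau^{-1}T\varphi_\tau W .$$

With $m=\int STu\,dx$, equation (10) becomes

$$(\partial_\sigma\mp\partial_r)Z_\pm=F:=\tau^2\Box\zeta=F_2-\bar\zeta_\sigma m_\sigma+F_3,\tag{13}$$

$$F_2=\tfrac12\tau^2\int S\mathcal N\,dx,\qquad F_3=\bar\zeta_rm_r+\tau^2\int S\mathcal C\,dx .$$

Insert (11) into $F_2$. The terms without a derivative of $f$ are

$$\tau\int\big[S^2T(2S^2-1)f\operatorname{Re}f-S^4T|f|^2\big]dx .$$

Since $S^2T=-\frac12(S^2)_x$ and $S^4T=-\frac14(S^4)_x$, they can be integrated by parts. Thus $F_2$ is a finite sum of terms

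$$\tau\int S^2c\;\partial_x^if\,\partial_x^jf\,dx,\qquad 0\le i\le2,\quad 1\le j\le2,\tag{14}$$

where each $f$ stands for its real or imaginary part. The restriction $j\ge1$ is the cancellation mentioned in the introduction.

**2.4. The a priori estimate.** Let $\|\cdot\|$ be the norm of $L^2(dx\,dr)$, and let

$$\|g\|_k^2=\|g\|^2+\|\partial_x^kg\|^2+\|\partial_r^kg\|^2 .$$

This norm is equivalent to that of $H^k$. For functions of $r$ alone, $L^2(dr)$ is used. For a function $Y$ write $\mathbf Y=(\nu Y,Y_x,\partial Y)$. Set $N=400$, $\delta=1/100$ and

$$M=\|\mathbf W\|_N+\|Z\|_N+\tau^{-1/2}\|\mathbf W\|_{N+1}+\tau^{-1}\|Z\|_{N+1}.$$

**Proposition.** *Let $\varepsilon$ be small and $\varepsilon\le\varepsilon_1\le\varepsilon^{2/3}$. Suppose that for $t_0\le\tau\le\tau^*$ and all $r$*

$$M\le\varepsilon_1\tau^\delta,\tag{B1}$$

$$|Z|\le\varepsilon_1(\rho/\tau)^{1/8},\qquad|\zeta|\le\varepsilon_1,\tag{B2}$$

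$$\|\mathbf W\|_{L^2_x}\le\varepsilon_1\rho^{-15/16},\tag{B3}$$

$$\|\mathbf W\|_{L^\infty_x}\le\varepsilon_1\tau^{-1/2},\qquad\|W_x\|_{L^2(|x|\le2\sqrt\tau)}\le\varepsilon_1\tau^{-3/4}.\tag{B4}$$

*Then the same bounds hold with $C\varepsilon$ in place of $\varepsilon_1$, where $C$ depends only on $R$.*

The set $\{t\ge t_0,\ |y|\le t-1,\ \tau\le t_0\}$ lies in the slab $t\le t_0^2$. Local theory gives the solution in this slab, with $s-K_0=O(\varepsilon)$ in $C^{N+5}$. So the quantities in (B1)–(B4) are $O(\varepsilon)$ at $\tau=t_0$.

In the variables $(\tau,x,r)$, (2) is a semilinear wave equation. Its smooth solution continues as long as the first derivatives stay bounded. Bounds (B1)–(B4) ensure this, and they keep $|s-K_0|$ small. Thus the Proposition, with $\varepsilon_1=\varepsilon^{2/3}$, gives global existence by continuity.

In the next two parts, (B1)–(B4) are assumed. Note that $\varepsilon_1^2\le\varepsilon$.

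## III. Estimates of the high derivatives

**3.1. Products.** We use the one-dimensional Gagliardo–Nirenberg product inequality

$$\|g^{(j)}h^{(k-j)}\|_{L^2}\lesssim\|g\|_\infty\|h^{(k)}\|_{L^2}+\|g^{(k)}\|_{L^2}\|h\|_\infty,\qquad0\le j\le k,\tag{15}$$

and the resulting composition estimate [11, Ch. 6]. The proof by integration by parts also applies when $h$ takes values in a Hilbert space.

The composition estimate gives $\|\Psi(u)-\Psi(0)\|_k\lesssim\|u\|_k$. Since $|a|\le1$, it also gives $\|\partial_r^kc\|_{L^2_r}\lesssim e^{-|x|}\|Z\|_k$ for $k\ge1$. Hence, for $b=b(r)$,

$$\begin{aligned}\|gh\|_k&\lesssim\|g\|_\infty\|h\|_k+\|g\|_k\|h\|_\infty,\\ \|bg\|_k&\lesssim\|b\|_\infty\|g\|_k+\|b\|_k\|g\|_{L^\infty_rL^2_x},\\ \|cg\|_k+\Big\|\int Scg\,dx\Big\|_k&\lesssim\|g\|_k+\|Z\|_k\|g\|_\infty,\\ \|Scb\|_k&\lesssim\|b\|_k+\|Z\|_k\|b\|_\infty .\end{aligned}\tag{16}$$

For $k=N,N+1$ let $U_k=\|\mathbf W\|_k+\tau^{-1/2}\|Z\|_k$. Then $U_N\le M$ and $U_{N+1}\le\tau^{1/2}M$.

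By (11) and $f_{xx}=f-W$, the components of $\tau^{1/2}\mathbf u$ are combinations of $cL\mathbf W$ and $c\,\partial a\,L\mathbf W$, with bounded coefficients depending only on $\tau$. Here $L\in\{1,\Lambda^{-2},\partial_x\Lambda^{-2}\}$ is bounded on every $L^p_x$. Therefore

$$|\mathbf u|+|\partial\zeta|\lesssim\frac{\varepsilon_1}\tau,\qquad\|\mathbf u\|_{L^2_x}\lesssim\tau^{-1/2}\|\mathbf W\|_{L^2_x},\qquad\|\mathbf u\|_k+\|\partial\zeta\|_k\lesssim\tau^{-1/2}U_k.\tag{17}$$

Equation (10) first gives $|\Box\zeta|\lesssim\varepsilon_1^2\tau^{-2}+\varepsilon_1|\Box\zeta|$, and the last term is absorbed. Then (16) and (17) give

$$\|\mathcal C\|_k\lesssim\varepsilon_1^2\tau^{-2}U_k+\varepsilon_1\tau^{-1/2}\|\Box\zeta\|_k,\qquad\|\Box\zeta\|_k\lesssim\varepsilon_1\tau^{-3/2}U_k+\|\mathcal C\|_k .$$

Absorbing once more, we obtain

$$\begin{gathered}|\Box\zeta|\lesssim\varepsilon_1^2\tau^{-2},\qquad\|\Box\zeta\|_k\lesssim\varepsilon_1\tau^{-3/2}U_k,\\|\mathcal C|\lesssim\varepsilon_1^2\tau^{-2}|\mathbf u|,\qquad\|\mathcal C\|_k\lesssim\varepsilon_1^2\tau^{-2}U_k .\end{gathered}\tag{18}$$

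The terms $G_1,G_2$ are quadratic and carry a factor $S$, and $\|S\mathbf u\|_{L^2_x}\lesssim\varepsilon_1/\tau$. So (16)–(18) give

$$\|G_1\|_k+\|G_2\|_k+\|G_3\|_k\lesssim\varepsilon_1\tau^{-1}U_k.\tag{19}$$

In the same way, using Sobolev's inequality for the last bound,

$$|m|\lesssim\varepsilon_1/\tau,\quad|m_\sigma|\lesssim\varepsilon_1,\quad\|m\|_k\lesssim\tau^{-1/2}U_k,\quad|m_r|\lesssim\varepsilon_1\tau^{\delta-1/2}.\tag{20}$$

Finally, (B3) and (B4) imply $\|e^{-|x|/2}W_x\|_{L^2_x}\lesssim\varepsilon_1\tau^{-3/4}$. The kernels of $\Lambda^{-2}$ and $\partial_x\Lambda^{-2}$ are bounded by $e^{-|x|}$. Hence, for $i,j$ as in (14),

$$|\partial_x^if|\lesssim\varepsilon_1\tau^{-1/2},\qquad|\partial_x^jf|\lesssim\varepsilon_1\tau^{-3/4}e^{|x|/2}.\tag{21}$$

**3.2. Energy and local smoothing.** Since $\nu$ and $\tau^{-2}$ decrease, multiplication of $PY$ by $\bar Y_\tau$ gives the energy inequality $\frac d{d\tau}\|\mathbf Y\|\le\|PY\|$.

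**Lemma 1.** *Let $I=[\tau_1,\tau_2]$ with $t_0\le\tau_1\le\tau_2\le2\tau_1$, and let $B=\sup_I\|\mathbf Y\|+\int_I\|PY\|\,d\tau$. Then*

$$\sup_x\|Y_x\|_{L^2(I\times\mathbb R_r)}\lesssim B,\qquad\sup_x\|Y\|_{L^2(I\times\mathbb R_r)}\lesssim\tau_1^{1/4}B .$$

*Proof.* The operator $P$ commutes with translations and reflections in $x$. For the first bound it is therefore enough to take $x=0$ and $Y$ odd. Multiply $PY$ by $\bar Y_x$, take the real part and integrate over $x>0$, $r\in\mathbb R$, $\tau\in I$ (Rellich's identity). The only boundary term at $x=0$ is $\frac12|Y_x|^2$, so

$$\sup_x\|Y_x\|^2_{L^2(I\times\mathbb R)}\lesssim\sup_I\|Y_x\|\Big(\sup_I\|Y_\tau\|+\int_I\|PY\|\,d\tau\Big).$$

Now split $Y=Y_{\rm low}+Y_{\rm high}$ at the $x$-frequency $\kappa=\tau_1^{-1/2}$. The last inequality, applied to $\partial_x^{-1}Y_{\rm high}$, bounds the squared norm of $Y_{\rm high}$ by $C\kappa^{-1}B^2$. Cauchy–Schwarz in frequency bounds that of $Y_{\rm low}$ by $C\kappa\tau_1B^2$. ∎

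For such an interval $I\subset[t_0,\tau^*]$ put $M_I=\sup_IM$. The next two subparts treat the four terms of $M$ and prove

$$M(\tau_2)\le M(\tau_1)+C\varepsilon_1M_I.\tag{22}$$

**3.3. The radiation.** The term $TQ(\varphi,W)$ is $\tau^{-1}$ times a bilinear expression in $Z$ and $T\partial W$. By (16), (B3) and (19),

$$\|PW\|_N\lesssim\varepsilon_1\tau^{-1}M.\tag{23}$$

With the energy inequality, this handles $\|\mathbf W\|_N$.

At order $N+1$ we need sources of size $\varepsilon_1\tau^{-1/2}M$. This bound holds for $\partial_x^{N+1}PW$, because $\varphi$ does not depend on $x$.

Put $\beta=\partial_r^{N+1}\varphi$. Apart from $TQ(\beta,W)$, the Leibniz terms of $\partial_r^{N+1}(TQ(\varphi,W))$ have the form $\tau^{-1}\partial_r^jZ\,\partial_r^{N-j}g$, with $g=\partial_r(T\partial W)$ and $j\le N$. We have $\|\partial_r^Ng\|\lesssim U_{N+1}$ and, by (B1), $\|g\|_{L^\infty_rL^2_x}\lesssim\varepsilon_1\tau^\delta$. So (15) and (19) give

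$$\|P\partial_r^{N+1}W-2iTQ(\beta,W)\|\lesssim\varepsilon_1\tau^{-1/2}M .$$

The remaining term is removed by passing to $Y=\partial_r^{N+1}W-i\beta TW$. Indeed,

$$P(\beta TW)-2TQ(\beta,W)=\beta P(TW)+2S^2Q(\beta,a)W+(\Box\beta-\tau^{-1}\beta_\tau)TW .$$

The factors on the right satisfy the following bounds.

- By the definition of $M$, $\|\beta\|+\|\partial\beta\|\lesssim M$.
- By (18), $\|\Box\beta\|\lesssim\varepsilon_1M/\tau$.
- We have $|P(TW)|\lesssim|PW|+S^2|\mathbf W|$, and (12) gives $\|PW\|_{L^2_x}\lesssim\varepsilon_1^2/\tau$. So $\|P(TW)\|_{L^2_x}\lesssim\varepsilon_1\tau^{-1/2}$.

Consequently $\|PY\|\lesssim\varepsilon_1\tau^{-1/2}M$. By (B3), the correction $\beta TW$ has energy norm $O(\varepsilon_1M)$. The energy inequality for $(W,\partial_x^{N+1}W,Y)$ now handles $\tau^{-1/2}\|\mathbf W\|_{N+1}$.

**3.4. The wall.** By (13) and (18),

$$\tfrac d{d\tau}\|Z\|_{N+1}\lesssim\tau^{-1}\|F\|_{N+1}\lesssim\varepsilon_1M .$$

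This handles $\tau^{-1}\|Z\|_{N+1}$.

For $\|Z\|_N$ we consider the three terms of $F$ separately. By (18) and (20), $\|F_3\|_N\lesssim\varepsilon_1M$.

For $F_2$, apply (15) to (14) at each fixed $x$ and use (21). For $l=0,N$ this gives

$$\|\partial_r^lF_2\|\lesssim\varepsilon_1^2M+\varepsilon_1\sum_{i,j}\int e^{-|x|}\Big(\tau^{1/2}\|\partial_r^l\partial_x^jf\|_{L^2_r}+\tau^{1/4}\|\partial_r^l\partial_x^if\|_{L^2_r}\Big)dx .$$

By (23), Lemma 1 applies to $\partial_r^lW$ with $B\lesssim M_I$. Its bounds are preserved by convolution with an integrable kernel. Since $j\ge1$, the two norms under the integral are $O(M_I)$ and $O(\tau_1^{1/4}M_I)$ in $L^2(I)$, uniformly in $x$. Cauchy–Schwarz in $\tau$ yields

$$\int_I\|F_2\|_N\,\frac{d\tau}\tau\lesssim\varepsilon_1M_I .$$

Without derivatives, the third term obeys $\|\bar\zeta_\sigma m_\sigma\|\lesssim\varepsilon_1M$. At order $N$ put

$$\Gamma=\sum_{j<N}\binom Nj\partial_r^j\bar\zeta_\sigma\,\partial_r^{N-j}m .$$

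Using $\zeta_{\sigma\sigma}=\zeta_{rr}+F$, we find

$$\begin{aligned}(\partial_\sigma\mp\partial_r)(\partial_r^NZ_\pm+\Gamma)={}&\partial_r^N(F_2+F_3)-m_\sigma\partial_r^N\bar\zeta_\sigma\mp\Gamma_r\\&+\sum_{j<N}\binom Nj\partial_r^j(\bar\zeta_{rr}+\bar F)\,\partial_r^{N-j}m .\end{aligned}$$

The term with $m_\sigma$ has norm $O(\varepsilon_1M)$ by (20). The functions $\Gamma$, $\Gamma_r$ and the terms with $\zeta_{rr}$ are sums of products $\partial_r^i\bar Z\,\partial_r^lm_r$ with $i+l\le N$. By (15), their norms are

$$\lesssim\|Z\|_\infty\|m\|_{N+1}+\|Z\|_N\|m_r\|_\infty\lesssim\varepsilon_1M .$$

The terms with $F$ have norm $\lesssim\|F\|_\infty\|m\|_N+\|F\|_N\|m\|_\infty\lesssim\varepsilon_1^2M$. The $L^2$ estimate for the transport equation, with $d\sigma=d\tau/\tau$, now completes the proof of (22).

Applied to all subintervals of $I$ starting at $\tau_1$, (22) gives $M_I\le(1-C\varepsilon_1)^{-1}M(\tau_1)$. Iteration over dyadic intervals yields

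$$M\lesssim\varepsilon\tau^{C\varepsilon_1}\le\varepsilon\tau^\delta.\tag{24}$$

Thus (B1) is improved. The next part improves the other three bounds.

## IV. Decay of the radiation and control of the domain wall

**4.1. Waves on the wall.** By (14) and (21), $|F_2|\lesssim\varepsilon_1^2\tau^{-1/4}$. By (B1), $|Z_r|\lesssim\varepsilon_1\tau^\delta$. With (13), (18) and (20), these give

$$(\partial_\sigma\mp\partial_r)(Z_\pm+\bar\zeta_\sigma m)=F_2+F_3+(\bar\zeta_{rr}+\bar F)m\mp(\bar\zeta_\sigma m)_r=O(\varepsilon_1^2\tau^{-1/4}).\tag{25}$$

The characteristics are the lines $\xi_\pm:=t\pm y=\mathrm{const}$. Since $\xi_+\xi_-=\tau^2$, the solution vanishes on such a line for $\tau\le\sqrt{\xi_\pm}$. Integrate (25) from $\tau=\max(t_0,\sqrt{\xi_\pm})$. This gives

$$|Z_\pm|\lesssim\varepsilon\,\xi_\pm^{-1/8}\le\varepsilon(\rho/\tau)^{1/8}.\tag{26}$$

Integration of $\zeta_r$ over $|r|\le\ln\tau$ gives $|\zeta|\lesssim\varepsilon$. This improves (B2).

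**4.2. Energy at fixed $r$.** For the rest of this part, $r$ is fixed and all norms are taken in $x$. Write (12) as

$$W_{\tau\tau}+\Lambda^2W=2iT\varphi_\tau W_\tau+G_1+G_2+G_4,\tag{27}$$

$$G_4=G_3+\tau^{-2}\big(W_{rr}-\tfrac14W-2iT\varphi_rW_r\big).$$

From (13), (17), (18), (24) and Sobolev's inequality in $r$,

$$\begin{gathered}\|G_1\|_{L^2}\lesssim\varepsilon\tau^{-3/2},\qquad\|\partial_\tau G_1\|_{L^2}+\|G_4\|_{L^2}\lesssim\varepsilon\tau^{\delta-2},\\ \|G_2\|_{L^2}\lesssim\varepsilon_1\tau^{-1}\min\big(\|\mathbf W\|_{L^2},\,\varepsilon_1\tau^{-1/2}\big).\end{gathered}\tag{28}$$

Define

$$\mathcal E^2=\|\Lambda(W-\Lambda^{-2}G_1)\|_{L^2}^2+\|W_\tau\|_{L^2}^2 .$$

Then $\|\mathbf W\|_{L^2}\lesssim\mathcal E+\varepsilon\tau^{\delta-1}$. In the derivative of $\mathcal E$, the source $G_1$ enters only through $\partial_\tau G_1$. Use the first bound on $G_2$ for $\tau\le\rho^2$ and the second for $\tau>\rho^2$. This gives

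$$\mathcal E'\lesssim\frac{\varepsilon_1}\tau\Big[(\rho/\tau)^{1/8}+\mathbf 1_{\tau\le\rho^2}\Big]\mathcal E+\varepsilon\tau^{\delta-2}+\varepsilon\tau^{-3/2}\mathbf 1_{\tau>\rho^2}.$$

At $\tau=\max(t_0,\rho)$ we have $\mathcal E\lesssim\varepsilon/\rho$, because $\mathcal E=0$ there if $\rho\ge t_0$. Gronwall's inequality gives $\mathcal E\lesssim\varepsilon\rho^{-1+\delta+C\varepsilon_1}$. Since $\tau\ge\rho$ on the support, this improves (B3).

**4.3. A linear decay estimate.** Let $w=(1+x^2/\tau)^{1/2}$ and $\gamma=1/200$.

**Lemma 2.** *Let $V_{\tau\tau}+\Lambda^2V=g$ on $[t_0,\tau^*]$, with zero initial data and $\|wg\|_{H^3}\le\tau^{-5/4-\gamma}$. Then*

$$|V|+|V_x|+|V_\tau|\lesssim\tau^{-1/2},\qquad\|V_x\|_{L^2(|x|\le2\sqrt\tau)}\lesssim\tau^{-3/4}.$$

*Proof.* The hypothesis implies

$$\|g\|_{W^{3,1}}\lesssim\tau^{-1-\gamma},\qquad\|xg\|_{L^2}+\sqrt\tau\,\|g\|_{L^2}\lesssim\tau^{-3/4-\gamma}.$$

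We use the standard dispersive estimate (see, e.g., [4] and [11, Ch. 7])

$$\|e^{i\vartheta\Lambda}h\|_\infty\lesssim(1+|\vartheta|)^{-1/2}\|h\|_{W^{2,1}} .$$

Since $\Lambda^{-1}$ is bounded on $L^1$, the first assertion follows from Duhamel's formula.

For the second, the Fourier transform gives the identity

$$\vartheta\,\partial_x\Lambda^{-1}\sin(\vartheta\Lambda)h=\cos(\vartheta\Lambda)(xh)-x\cos(\vartheta\Lambda)h .$$

Use it for $\vartheta=\tau-\tau'\ge1$, and use the trivial $L^2$ bound for $\vartheta<1$. With $J=\{|x|\le2\sqrt\tau\}$ and $g=g(\tau')$,

$$\|V_x(\tau)\|_{L^2(J)}\lesssim\int_{t_0}^\tau\frac{\|(1+|x|)g\|_{L^2}+\|x\cos(\vartheta\Lambda)g\|_{L^2(J)}}{1+\vartheta}\,d\tau' .$$

The first term of the numerator is $O(\tau'^{-3/4-\gamma})$. So is the second when $\tau'\ge\tau/2$. Together these contribute $O(\tau^{-3/4-\gamma}\ln\tau)$.

For $\tau'<\tau/2$, the dispersive estimate and $\|x\|_{L^2(J)}\lesssim\tau^{3/4}$ bound the second term by $C\tau^{1/4}\tau'^{-1-\gamma}$. This contributes $O(\tau^{-3/4})$. ∎

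**4.4. Removal of the long-range rotation.** The term $2iT\varphi_\tau W_\tau$ in (27) is too large for Lemma 2. We remove it outside $J=\{|x|\le2\sqrt\tau\}$ by a change of phase.

Take a smooth real $\chi$ with $\chi(\xi)=\operatorname{sgn}\xi$ for $|\xi|\ge2$. Take a smooth $\chi_0(\tau)$ equal to $0$ near $t_0$ and to $1$ for $\tau\ge t_0+1$. Set

$$\Theta=\chi(x/\sqrt\tau)\,\big[\varphi(\tau,r)-\varphi(\tau^*,r)\big],\qquad V=\chi_0e^{-i\Theta}W,\qquad g=V_{\tau\tau}+\Lambda^2V .$$

For $|x|\ge\tau$, formula (7) applies. Its right side vanishes at $\zeta=0$, and all its derivatives in $(x,\zeta)$ are $O(e^{-|x|})$. By (24) and subpart 4.1, $g$ and its $x$-derivatives are therefore $O(\varepsilon\tau e^{-|x|})$ in this region. The region is negligible below, and outside it $w\lesssim\sqrt\tau$.

For $\tau\le t_0+1$, (24) gives both $\|wg\|_{H^3}\lesssim\varepsilon$ and the improvement of (B4). For $\tau<\rho$ we have $g=0$. For the remaining $\tau$, (27) gives

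$$\begin{aligned}e^{i\Theta}g={}&G_1+G_2+G_4-(i\Theta_{\tau\tau}+\Theta_\tau^2)W\\&+2i(T\varphi_\tau-\Theta_\tau)W_\tau+2i\Theta_xW_x+(i\Theta_{xx}+\Theta_x^2)W .\end{aligned}\tag{29}$$

Let $d=\varepsilon_1(\rho/\tau)^{1/8}$. By (B2), $|\varphi(\tau,r)-\varphi(\tau^*,r)|\lesssim d$. Using also $\zeta_{\sigma\sigma}=\zeta_{rr}+F$, we get

$$\sqrt\tau\,|\Theta_x|+\tau|\Theta_{xx}|+\tau|\Theta_\tau|\lesssim d,\qquad|\Theta_{\tau\tau}|\lesssim\varepsilon_1\tau^{\delta-2}.$$

We have $|G_1|+|G_2|\lesssim\varepsilon\tau^{-3/2}S$. With (28), this shows that the first line of (29) contributes $O(\varepsilon\tau^{\delta-3/2})$ to $\|wg\|_{L^2}$.

Outside $J$, the second line equals $2i(T-\operatorname{sgn}x)\varphi_\tau W_\tau$ and contributes $O(\varepsilon e^{-\sqrt\tau})$. Inside $J$, by (B3) and (B4), it contributes at most a constant times

$$d\big(\tau^{-1}\|\mathbf W\|_{L^2(J)}+\tau^{-1/2}\|W_x\|_{L^2(J)}\big)\lesssim d\,\varepsilon_1\min\big(\tau^{-5/4},\ \tau^{-1/2}\rho^{-15/16}\big).$$

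The minimum is at most the geometric mean with weights $13/15$ and $2/15$, which is $\tau^{-23/20}\rho^{-1/8}$. The factor $\rho^{1/8}$ in $d$ cancels. Hence, uniformly in $r$,

$$\|wg\|_{L^2}\lesssim\varepsilon\tau^{-51/40}.$$

Next, by (17), (24) and Sobolev's inequality in $r$, the functions $\mathbf W$, $W_r$, $W_{rr}$ and $\tau^{1/2}\mathbf u$ are $O(\varepsilon\tau^\delta)$ in the algebra $H^{396}_x$. So (29) gives the crude bound $\|wg\|_{H^{396}}\lesssim\varepsilon\tau$. By interpolation,

$$\|wg\|_{H^3}\lesssim\varepsilon\,\tau^{-\frac{51}{40}+\frac1{132}\cdot\frac{91}{40}}\le\varepsilon\tau^{-5/4-\gamma}.$$

Lemma 2 now applies. Return to $W=e^{i\Theta}V$, and note that

$$\|\Theta_xV\|_{L^2(J)}\lesssim\tau^{-1/4}\|V\|_\infty,\qquad\tau^{-1}|W_r|\lesssim\varepsilon\tau^{\delta-1}.$$

This improves (B4).

Thus the Proposition is proved. The solution is global, and all the preceding estimates hold with $\varepsilon_1=C\varepsilon$.

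## V. Outcome of the interaction

**5.1. Survival of the wall.** Statement 1 follows from (B2) and (17), and from local theory where $\tau\le t_0$. On the support, $\tau^2\ge t$.

**5.2. Travelling waves.** In the coordinates $\xi_\pm$ we have $Z_\pm=2\xi_\pm\,\partial\zeta/\partial\xi_\pm$. By (20) and (25), $Z_+$ has a limit as $\xi_-\to\infty$ with $\xi_+$ fixed, and the error is $O(\varepsilon^2\tau^{-1/4})$. Denote this limit by $2\xi_+\Phi_+'(\xi_+)$, with $\Phi_+=0$ on $(-\infty,1]$. Define $\Phi_-$ in the same way.

Bound (26) gives $|\Phi_\pm'(\xi)|\lesssim\varepsilon\xi^{-9/8}$. For $\xi_\pm\ge1$ and $\xi_\mp\ge t_0^2$,

$$|\partial\zeta/\partial\xi_\pm-\Phi_\pm'(\xi_\pm)|\lesssim\varepsilon^2\xi_\pm^{-9/8}\xi_\mp^{-1/8}.$$

Integration from $\xi_\pm=1$ gives $\zeta=\Phi_\pm(\xi_\pm)+O(\varepsilon^2\xi_\mp^{-1/8})$. Letting both variables tend to infinity shows that $\Phi_+$ and $\Phi_-$ have the same limit $\zeta_\infty$. Since $\max(\xi_+,\xi_-)\ge t$ and $|\Phi_\pm(\xi)-\zeta_\infty|\lesssim\varepsilon\xi^{-1/8}$, statement 2 follows.

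**5.3. Scattering.** Let $t\ge t_0^2$, so that $\tau\ge t_0$ on the support. Use (12), (B2), (B3), (18) and (28), and bound the minimum in (28) by the geometric mean with weights $3/4$ and $1/4$. Since $\rho\ge t/\tau$, this gives

$$\|(\Box+1)v-S^3Q(\zeta,\zeta)\|_{L^2_x}\lesssim\varepsilon^2\tau^{-13/8}\rho^{-2/3}\le\varepsilon^2t^{-2/3}(t^2-y^2)^{-23/48}.$$

The $L^2$ norm of the right side over $|y|<t$ is $O(\varepsilon^2t^{-9/8})$. By (26), $|Q(\zeta,\zeta)|\lesssim\varepsilon^2(\xi_+\xi_-)^{-9/8}$, and this function is supported in $\xi_\pm\ge1$. Hence

$$\|(\Box+1)v\|_{L^2(dx\,dy)}\lesssim\varepsilon^2t^{-9/8}.$$

This is integrable in $t$. So there is a free Klein–Gordon wave $v_+$ with $v-v_+\to0$ in the energy norm.

Put $T_\infty=\tanh(x+a_\infty)$ and $u_+=(T_\infty-\partial_x)\Lambda^{-2}v_+$. By the factorization in subpart 2.2, $u_+$ solves the equation in statement 3. By (11),

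$$u-u_+=(T-\partial_x)\Lambda^{-2}(v-v_+)+(T-T_\infty)\Lambda^{-2}v_+ .$$

By (26), $\zeta_t$ and $\zeta_y$ are bounded, so the first term tends to zero in the energy norm. In the second, $T-T_\infty$ and its first derivatives are $O(e^{-|x|})$.

For any finite-energy free Klein–Gordon wave, the energy weighted by $e^{-|x|}$ tends to zero. Indeed, for $C_c^\infty$ data the wave and its derivatives are $O(1/t)$ and are supported in $|y|\le t+C$. The general case follows by density. This disposes of the second term and gives the decay in strips. Statement 3 is proved.

**5.4. Shift and rotation.** Let $\zeta^0$ solve $\Box'\zeta^0=0$ with the same data as $\zeta$ at $t=t_0$. By (10), $\Box\zeta=O(\varepsilon^2)$ for $t\le t_0^2$. So $\zeta-\zeta^0$ and its first derivatives are $O(\varepsilon^2)$ at $\tau=t_0$.

The quantities $\zeta^0_\sigma\pm\zeta^0_r$ are constant on the characteristics. Subtracting them in (25) and repeating subpart 4.1 gives $|\zeta-\zeta^0|\lesssim\varepsilon^2$. By d'Alembert's formula,

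$$\zeta_\infty=\tfrac12\int\zeta_t(t_0,y)\,dy+O(\varepsilon^2).$$

At $t=t_0$, the complex component of $s_t$ is $u_t+S\zeta_t+O(\varepsilon^2)$, and (6) gives $\int Su_t\,dx=O(\varepsilon^2)$. Moreover $SE_1=\partial_xK$ and $SE_2=e_3\times K$. Therefore

$$2\zeta_t=\int s_t\cdot(s_x+i\,e_3\times s)\,dx+O(\varepsilon^2).$$

Integration over $|y|\le R$ gives $\zeta_\infty=\frac14(-\mathcal P+i\mathcal J)+O(\varepsilon^2)$. The Theorem is proved. ∎

## VI. Conclusion

For walls without isospin rotation, the simulations of [1] showed survival of the wall, decay of the incident pulse and waves along the wall. For all sufficiently small, smooth, compactly supported pulses, these effects are now proved on an infinite time interval and without symmetry assumptions. Taking $s_2=0$ gives the same result for the line kink of the (2+1)-dimensional SG equation.

The theorem also identifies the final state. On the infinite plane a small pulse does not change the asymptotic velocity of the wall. To leading order, it shifts the wall by $\mathcal P/4$ and rotates its isospin plane by $\mathcal J/4$.

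The threshold $\varepsilon_0$ is not computed, and no claim is made about the finite-amplitude breathers simulated in [1]. Walls with a rotating phase $\varphi=\omega t$, $\omega\ne0$, for which reflection was observed in [1], are not covered. The number of derivatives in (4) has not been optimized.
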